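# THE TITS ALTERNATIVE FOR CLOSED NONPOSITIVELY CURVED REAL ANALYTIC MANIFOLDS WITHOUT 3-FLATS

Claude

*Autonomous unpublished manuscript*

ABSTRACT. Let $M$ be a closed nonpositively curved real analytic manifold, of any dimension, whose fundamental group does not contain $\mathbb Z^3$. We show that every subgroup of $\pi_1(M)$ is virtually abelian or contains a free group of rank two. The same holds for all closed nonpositively curved real analytic 4-manifolds, which settles the cases left open by Xie [Xie04], and for smooth manifolds whose 2-flats are nondegenerate.

## 1. INTRODUCTION

The Tits alternative goes back to the theorem of Tits [Tit72] on linear groups. Here a group *satisfies the Tits alternative* if each of its subgroups is virtually abelian or contains a free group $F_2$ of rank two. It is a long-standing question whether this holds for every group acting geometrically on a Hadamard space. The question is open even for fundamental groups of closed nonpositively curved manifolds.

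Adams and Ballmann [AB98] proved that amenable subgroups of such groups are virtually abelian. The alternative is known for cube complexes [SW05], for spaces with isolated flats [HK05], and for 2-dimensional complexes [OP22]. Hou, Izeki, Ji, Karlsson and Wu [HIJKW26] recently used random walks to rule out infinite torsion subgroups. For spaces without 3-flats, Stadler [Sta22], after work of Ricks [Ric19], proved rank rigidity and deduced a form of the Tits alternative. Rank rigidity concerns the cocompact group, however, and a rank one element of that group gives no control over subgroups which contain none.

For manifolds the closest earlier work is due to Xie [Xie04]. He proved the alternative in dimension 3. In dimension 4 he proved it for real analytic metrics under either of two further assumptions: that the higher rank submanifolds form no cycle, or that all singular angles have the same value, greater than $2\pi/5$. His proof rests on the classification of flats by Schroeder [Sch89] and of Tits boundaries by Hummel and Schroeder [HS98], both special to dimension 4.

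In this paper we remove these assumptions, and we treat manifolds of every dimension without classifying their flats.

**Theorem 1.1.** *Let $M$ be a closed nonpositively curved real analytic manifold. If $\pi_1(M)$ does not contain $\mathbb Z^3$, or if $\dim M\le 4$, then $\pi_1(M)$ satisfies the Tits alternative.*

Analyticity can be traded for a curvature condition. Call a 2-flat $F$ in a Hadamard manifold *nondegenerate* if it has a point $x$ at which every nonzero normal vector spans a negatively curved plane with some vector of $T_xF$.

**Theorem 1.2.** *Let $M$ be a closed nonpositively curved $C^\infty$ manifold. If every 2-flat in its universal cover is nondegenerate, then $\pi_1(M)$ satisfies the Tits alternative. In particular this holds if every 3-dimensional subspace of every tangent space contains a negatively curved plane.*

Both theorems come from a criterion for general Hadamard spaces. Let $\Theta(X)\subset(0,\pi)$ be the set of angles between two singular directions of a 2-flat of $X$ (Definition 2.1).

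**Theorem 1.3.** *Let $\Gamma$ act geometrically on a proper Hadamard space $X$ without 3-flats. If $\Theta(X)$ has Lebesgue measure zero, then $\Gamma$ satisfies the Tits alternative.*

We do not settle the question for manifolds of dimension at least 5 whose universal covers contain 3-flats, nor for smooth manifolds with degenerate flats.

The starting point is an idea of Hindawi [Hin04]. He controls the asymptotic cones of an analytic 4-manifold by moving large configurations back to a compact set and reading off their limits in the Tits boundary. The feature of the cone that he singles out is a plane with two different singular directions. We show that such a crossing in a cone always comes from a flat of $X$ with two singular directions, *at the same angle*. A nonamenable subgroup which fixes no ideal point and contains no $F_2$ turns out to produce crossings at a non-null set of angles. In an analytic manifold only finitely many angles occur.

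Section 2 collects the background. In Section 3 we use a random walk to set up ping-pong on the ideal boundary. In Section 4 we show how the failure of ping-pong produces crossings in asymptotic cones. Section 5 estimates $\Theta(X)$ for manifolds, and Section 6 completes the proofs.

## 2. BACKGROUND

By a Hadamard space we mean a complete CAT(0) space. Our general references are [BGS85] and [BH99]. In the whole paper $X$ is a proper Hadamard space with base point $o$, and $\Gamma$ acts on it geometrically, that is, properly discontinuously and cocompactly by isometries.

We write $\partial_\infty X$ for the ideal boundary with the cone topology, $\partial_TX$ for the same set with the Tits metric $Td$, and $\angle=\min(Td,\pi)$. Closed $\angle$-balls are written $B(\xi,t)$. Let $\angle_p^R(\xi,\eta)$ be the comparison angle at $p$ of the points at distance $R$ on the geodesics from $p$ to $\xi$ and to $\eta$. It is continuous in $\xi,\eta$, and for ideal points it increases to $\angle(\xi,\eta)$ as $R\to\infty$.

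We use the following known results.

1. $\angle$ and $Td$ are lower semicontinuous for the cone topology. The space $\partial_TX$ is CAT(1), and points at finite Tits distance are joined by a geodesic [BH99, II.9].
2. In any Hadamard space, two rays from a point span a flat sector if their angle is less than $\pi$ and equals the Tits angle of their end points [BH99, II.9]. Hence the ideal boundary of the parallel set $P(c)=\mathbb R\times Q$ of a line $c$ consists of the points $\xi$ with $\angle(\xi,c(\infty))+\angle(\xi,c(-\infty))=\pi$.
3. If $X$ has no 3-flat, then $\partial_TX$ has geometric dimension at most 1, and every asymptotic cone of $X$ has geometric dimension at most 2 [Kle99, Theorem C]. Here dimension 0 means discrete, and dimension at most $n$ means that all spaces of directions have dimension at most $n-1$.
4. If $X$ has no 3-flat, every isometrically embedded circle of length $2\pi$ in $\partial_TX$ bounds a 2-flat. This follows from (3) and [Lee00, Proposition 2.1].
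5. In a real analytic Hadamard manifold the parallel set of a line or a flat is a complete totally geodesic submanifold. If the manifold covers a closed manifold $M$ and contains a $k$-flat, then $\pi_1(M)$ contains $\mathbb Z^k$ [BS91].
6. Amenable subgroups of $\Gamma$ are virtually abelian [AB98].

If two points of a CAT(1) space are at distance $\pi$, a *midpoint* of them is a point at distance $\pi/2$ from both.

**Definition 2.1.** Let $F\subset X$ be a 2-flat. A point $u\in\partial_TF$ is *singular* if $u$ and its antipode $-u\in\partial_TF$ have a midpoint outside $\partial_TF$. The corresponding direction of $F$ is also called singular. A number $\theta\in(0,\pi)$ belongs to $\Theta(X)$ if some 2-flat has two singular directions at angle $\theta$.

Let $\Sigma$ be a CAT(1) space of dimension at most 1, so that all angles in $\Sigma$ are $0$ or $\pi$. If $p,x,y$ span a small triangle and $m$ is the point of $\overline{xy}$ nearest to $p$, then $\overline{px}$ and $\overline{py}$ both pass through $m$. So small balls are $\mathbb R$-trees. In particular, two geodesics from a point either share an initial segment or together form a local geodesic. The same argument shows that a Hadamard space of dimension at most 1 is an $\mathbb R$-tree.

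**Lemma 2.2.** *Let $\Sigma$ be a CAT(1) space of dimension at most 1.*

*(a) Distinct midpoints of two points at distance $\pi$ are at distance $\pi$ from each other.*

*(b) If a geodesic triangle has sides of length at most $2\pi/3$, then its three sides have a common point, or it is an isometrically embedded circle of length $2\pi$.*

*Proof.* (a) Let $m\ne m'$ be midpoints of $a,b$. Geodesics of length less than $\pi$ are unique, so the two geodesics from $a$ to $b$ through $m$ and $m'$ share no initial segment. Thus $\overline{ma}\cup\overline{am'}$ is a local geodesic of length $\pi$, hence a geodesic.

(b) At each vertex take the maximal common initial segment of the two sides. If two of these segments meet, we get a point on all three sides. Otherwise, deleting them leaves a closed local geodesic, which must have length at least $2\pi$. So nothing was deleted, and the triangle is a closed local geodesic of length $2\pi$. Such a curve is isometrically embedded. $\square$

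## 3. PING-PONG AT INFINITY

In this section $H\le\Gamma$ is finitely generated and nonamenable. No assumption is made on the flats of $X$.

Let $\mu$ be the uniform measure on a finite symmetric generating set of $H$. Let $Z_k=g_1\cdots g_k$ be the random walk with independent steps of law $\mu$. The number of $h\in H$ with $d(o,ho)\le R$ grows at most exponentially in $R$. By Kesten's theorem, $\max_h\mathbb P(Z_k=h)$ decays exponentially in $k$. Hence the drift $\ell=\lim d(o,Z_ko)/k$ is positive. By the theorem of Karlsson and Margulis [KM99], there is almost surely a point $\xi\in\partial_\infty X$ such that the ray $c_\xi$ from $o$ to $\xi$ satisfies

$$d(Z_ko,c_\xi(\ell k))/k\longrightarrow0. \tag{3.1}$$

Let $\nu$ be the law of $\xi$, and let $\Lambda$ be its support. Then $\nu=\sum_g\mu(g)\,g_*\nu$, and $\Lambda$ is $H$-invariant.

**Lemma 3.1.** *(a) $\angle(\xi,\eta)=\pi$ for $\nu\times\nu$-almost every pair. In particular, Tits compact sets are $\nu$-null.*

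*(b) For all $\xi,\eta\in\Lambda$ there are $h_k\in H$ with $h_ko\to\xi$ and $h_k^{-1}o\to\eta$.*

*(c) Every $H$-invariant Borel subset of $\Lambda\times\Lambda$ has measure $0$ or $1$.*

*Proof.* (a) Let $Z_k'$ be an independent copy of the walk, with limit $\eta$. Since $Z_k^{-1}Z_k'$ has the law of $Z_{2k}$, the quotient $d(Z_ko,Z_k'o)/k$ tends to $2\ell$ in probability. By (3.1) it also tends to $2\ell\sin(\angle(\xi,\eta)/2)$. This gives the first claim. It follows that balls of radius $\pi/4$ are null, which gives the second.

(b) Put $W_k=g_{2k}^{-1}\cdots g_{k+1}^{-1}$. The pair $(W_k,Z_{2k}^{-1})$ has the law of $(Z_k,Z_{2k})$. So, in a metric on $X\cup\partial_\infty X$, the distance from $Z_{2k}o$ to $Z_ko$ and the distance from $Z_{2k}^{-1}o$ to $W_ko$ tend to zero in probability. As $Z_k$ and $W_k$ are independent, $(Z_{2k}o,Z_{2k}^{-1}o)$ converges in law to $\nu\times\nu$.

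(c) Extend $(g_i)$ to a two-sided independent sequence, and let $\eta=\lim g_0^{-1}g_{-1}^{-1}\cdots g_{-k}^{-1}o$. The shift replaces $(\xi,\eta)$ by $(g_1^{-1}\xi,g_1^{-1}\eta)$, and it is ergodic. $\square$

The next lemma is the $\pi$-convergence of Papasoglu and Swenson [PS09].

**Lemma 3.2.** *Suppose that $h_ko\to\xi$, $h_k^{-1}o\to\eta$, $q_k\to q$ and $h_kq_k\to q'$, where $\xi,\eta,q_k\in\partial_\infty X$. Then $\angle(q,\eta)+\angle(q',\xi)\le\pi$.*

*Proof.* Fix $R$. For large $k$, comparison in the triangle with vertices $o,h_k^{-1}o,q_k$ gives
$$\angle^R_o(q_k,h_k^{-1}o)+\angle^R_{h_k^{-1}o}(q_k,o)\le\pi.$$
The second term equals $\angle_o^R(h_kq_k,h_ko)$. Let $k\to\infty$ and then $R\to\infty$. $\square$

**Proposition 3.5** and Section 4 will use ping-pong through the following statement.

**Proposition 3.3.** *Let $L\subset\partial_\infty X$ be closed and $H$-invariant, let $0<t\le\pi/2$, and let $\xi_1,\dots,\xi_4\in\Lambda$. Suppose that each set $A_i=L\cap B(\xi_i,t)$ is nonempty, and is disjoint from $B(\xi_j,\pi-t)$ for all $j\ne i$. Then $H$ contains $F_2$.*

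*Proof.* The sets $A_i$ are compact and pairwise disjoint. Choose disjoint open neighborhoods $U_i$ of them in $L$, such that $\overline{U_i}$ misses $B(\xi_j,\pi-t)$ for $j\ne i$. Take $h_k$ as in Lemma 3.1(b) for the pair $(\xi_1,\xi_2)$.

Let $j\ne2$ and $q_k\in U_j$. By Lemma 3.2, every accumulation point of $h_kq_k$ lies in $A_1$. Hence $h_kU_j\subset U_1$ for large $k$. In the same way $h_k^{-1}U_j\subset U_2$ for $j\ne1$ and large $k$. Fix such an element $h=h_k$, and construct $h'$ likewise from $(\xi_3,\xi_4)$. By the ping-pong lemma, $h$ and $h'$ generate a free group of rank two. $\square$

For $x\in\partial_\infty X$ put
$$\varphi(x)=\sup_{\xi\in\Lambda}\angle(x,\xi).$$
This function is $H$-invariant and lower semicontinuous. Let $r$ be its minimum. By Lemma 3.1(a), $r\ge\pi/2$. The point of the next lemma is that it holds for *every* $x$. Its proof is the maximum principle familiar from Furstenberg's theory of stationary measures.

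**Lemma 3.4.** *For every $x\in\partial_\infty X$ we have $\angle(x,\xi)\ge r$ for $\nu$-almost every $\xi$. Moreover, for every $m\in\mathbb N$ there is $R_m$ with the following property. For all $h\in H$ and $x_1,\dots,x_m\in\partial_\infty X$ there is $\xi\in\Lambda$ with*
$$\angle^{R_m}_{ho}(x_i,\xi)>r-1/m\qquad(i=1,\dots,m).$$

*Proof.* Fix $s<r$ and let $f(x)=\nu(B(x,s))$. This function is upper semicontinuous, and $f(x)=\sum_g\mu(g)f(g^{-1}x)$. Let $x_0$ be a point where it is maximal. Then $f$ is constant on $Hx_0$, so
$$\mathbb P\big(\xi\in B(x_0,s)\mid g_1,\dots,g_k\big)=f(Z_k^{-1}x_0)=f(x_0)$$
for all $k$. Therefore $f(x_0)\in\{0,1\}$. The value $1$ would give $\varphi(x_0)\le s<r$. So $f=0$, which proves the first claim.

For the second claim we may take $h=1$, since $\Lambda$ is invariant. By the first claim, for each tuple $(x_i)$ there are $\xi\in\Lambda$ and $R$ with $\angle_o^R(x_i,\xi)>r-1/m$ for all $i$. These inequalities persist for nearby tuples and larger $R$. Now use the compactness of $(\partial_\infty X)^m$. $\square$

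**Proposition 3.5.** *Suppose that $H$ does not contain $F_2$. Then $Td\le\pi$ on $\Lambda\times\Lambda$. If moreover $X$ has no 3-flat and $H$ fixes no point of $\partial_\infty X$, then $r>\pi/2$.*

*Proof.* The set $\{Td\le\pi\}$ is closed and invariant in $\Lambda\times\Lambda$. If it is not everything, it is null by Lemma 3.1(c). Then there are four points of $\Lambda$ at pairwise Tits distance greater than $\pi$. Proposition 3.3, with $L=\partial_\infty X$ and $t=\pi/2$, gives a contradiction.

Under the further assumptions, suppose that $r=\pi/2$. The invariant set $\{\varphi=r\}$ contains two points $q\ne q'$. Both are midpoints of any two points of $\Lambda$ at distance $\pi$, so $\angle(q,q')=\pi$ by Lemma 2.2(a). Now every point of $\Lambda$ is a midpoint of $q,q'$. So distinct points of $\Lambda$ are at distance $\pi$. Since $\Lambda$ is infinite, Proposition 3.3 applies with $L=\Lambda$ and $t=\pi/2$, again a contradiction. $\square$

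## 4. THE ASYMPTOTIC CONE OF $X$

We keep the notation of Section 3, and now assume that $X$ has no 3-flat. This section is devoted to the following result.

**Theorem 4.1.** *If $H$ fixes no point of $\partial_\infty X$ and does not contain $F_2$, then $\Theta(X)$ is not a null set.*

Fix a nonprincipal ultrafilter $\omega$. For a sequence $\lambda_k\to\infty$ let $Y=\omega\text{-}\lim(X,\lambda_k^{-1}d,o)$. This is a Hadamard space whose spaces of directions $\Sigma_y$ have dimension at most 1. We write $o$ also for its base point.

The ray $c_\xi$ gives a ray $\rho_\xi$ in $Y$, and
$$d(\rho_\xi(s),\rho_\eta(t))^2=s^2+t^2-2st\cos\angle(\xi,\eta).$$
So if $\gamma\colon[0,\pi]\to\partial_TX$ is a geodesic, the rays $\rho_{\gamma(t)}$ fill a flat half plane $\Pi_\gamma\subset Y$.

**Definition 4.2.** Let $y$ be an interior point of a flat half plane $\Pi\subset Y$, and let $\pm u$ be the directions at $y$ of a segment of $\Pi$ through $y$. The segment *branches at $y$* if some segment issuing from $y$ has a direction which is a midpoint of $\pm u$ and is not tangent to $\Pi$.

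We first pass from $Y$ back to $X$. As in [Hin04, Section 3], we move a large configuration to a compact set and take its limit in the Tits boundary. To keep the limit from folding, we center the configuration at a barycenter, a device taken from [Kle99].

**Proposition 4.3.** *Suppose that two segments of $\Pi$ cross at $y$ at an angle $\theta\in(0,\pi)$, and that both branch at $y$. Then $\theta\in\Theta(X)$.*

*Proof.* Let $C\subset\Sigma_y$ be the circle of directions tangent to $\Pi$. Let $\pm u$ and $\pm u'$ be the directions of the two segments, let $\pm n$ and $\pm n'$ be their midpoints in $C$, and let $z$ and $z'$ be the midpoints given by Definition 4.2. Choose three equally spaced points $v_1,v_2,v_3\in C$. We give these thirteen directions $v$ the following weights $w_v$:

- weight $1$ to $v_1,v_2,v_3$;
- weight $1/10$ to $n,-n,z$ and to $n',-n',z'$;
- weight $0$ to $\pm u,\pm u'$.

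For small $\delta>0$ let $p_v$ be the point at distance $\delta$ from $y$ on a fixed segment with direction $v$, taken in $\Pi$ if $v\in C$. Then $y$ is the unique minimum point of $\sum w_v\,d(p_v,\cdot)^2$. Indeed, $y$ is the barycenter of $p_{v_1},p_{v_2},p_{v_3}$, because $\Pi$ is flat and convex. By Lemma 2.2(a), $y$ also bisects the segment between any two of $p_n,p_{-n},p_z$, and likewise for the primed triple.

Represent $p_v$ by a sequence $p_{v,k}\in X$, and let $y_k$ minimize $\sum w_v\,d(p_{v,k},\cdot)^2$. By uniqueness, $(y_k)$ represents $y$. Choose $\gamma_k\in\Gamma$ moving $y_k$ into a fixed compact set. Along $\omega$, the points $\gamma_ky_k$ converge to some $y_*$, and the points $\gamma_kp_{v,k}$ converge to ideal points $\zeta_v$. By monotonicity, $\angle(\zeta_v,\zeta_{v'})$ is at most the comparison angle of $p_v,p_{v'}$ at $y$. The functions
$$\frac{d(\gamma_kp_{v,k},\cdot)^2-d(p_{v,k},y_k)^2}{2\delta\lambda_k}$$
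converge along $\omega$ to the Busemann function $b_{\zeta_v}$ vanishing at $y_*$. Hence $\sum w_vb_{\zeta_v}$ is minimal at $y_*$.

Let $\delta\to0$ along a sequence for which $y_*$ and all the $\zeta_v$ converge. We obtain ideal points, still called $\zeta_v$, such that
$$\angle(\zeta_v,\zeta_{v'})\le\angle_y(v,v') \tag{4.1}$$
and such that $\sum w_vb_{\zeta_v}$ has a minimum. The asymptotic slope of $b_\zeta$ along a ray to $x$ is $-\cos\angle(\zeta,x)$. Therefore
$$\sum_v w_v\cos\angle(\zeta_v,x)\le0\qquad\text{for all }x\in\partial_\infty X. \tag{4.2}$$

Apply Lemma 2.2(b) to the triangle with vertices $\zeta_{v_i}$. Suppose that its sides have a common point $x$, and put $a_i=\angle(x,\zeta_{v_i})$. For $i\neq j$ we have $a_i+a_j\le2\pi/3$, so
$$\cos a_i+\cos a_j=2\cos\tfrac{a_i+a_j}2\cos\tfrac{a_i-a_j}2\ge\tfrac12 .$$
The sum in (4.2) is then at least $3/4-6/10>0$, which is impossible. So the triangle is a circle of length $2\pi$, and it bounds a 2-flat $F$. By (4.1), on the chosen directions in $C$ the map $v\mapsto\zeta_v$ agrees with an isometry $C\to\partial_TF$. Again by (4.1), $\zeta_z$ is a midpoint of $\zeta_{\pm u}$, and $\zeta_{z'}$ is a midpoint of $\zeta_{\pm u'}$.

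Suppose that $\zeta_z\in\partial_TF$. Then one of the two points $x=\zeta_{\pm u'}$ satisfies $\cos\angle(\zeta_z,x)=\sin\theta>0$. For this $x$, the terms of $v_1,v_2,v_3$ in (4.2) add up to zero, the terms of $\pm n$ cancel, and the terms of $\pm n',z'$ vanish. This contradicts (4.2). Thus $\zeta_u$ is singular, and by symmetry so is $\zeta_{u'}$. $\square$

From now on $H$ is as in Theorem 4.1. By Proposition 3.5, $r>\pi/2$. Put
$$K=\{\varphi=r\}\ \text{ if } r<\pi,\qquad K=\Lambda\ \text{ if } r=\pi.$$
In both cases $K$ is nonempty, closed and $H$-invariant, and
$$Td(q,\xi)\le r\qquad\text{for all } q\in K,\ \xi\in\Lambda. \tag{4.3}$$

**Lemma 4.4.** *Let $\gamma\colon[0,\pi]\to\partial_TX$ be a geodesic, and let $q\in K$ be an interior point of $\gamma$. Let $x$ be a point of the boundary line of $\Pi_\gamma$ which is represented by a sequence $(h_ko)$ with $h_k\in H$. Then the ray from $x$ parallel to $\rho_q$ branches at each of its points $y\ne x$.*

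*Proof.* For $p\in\gamma$, the rays from $h_ko$ to $p$ define a ray $\rho^x_p$ in $Y$. It is asymptotic to $\rho_p$, so it is the ray of $\Pi_\gamma$ from $x$ parallel to $\rho_p$. These rays fill $\Pi_\gamma$.

Let $p_1,p_2,\dots$ be dense in $\gamma$. Choose $m(k)\to\infty$ so slowly that $R_{m(k)}/\lambda_k\to0$. Apply Lemma 3.4 to $h_k$ and $p_1,\dots,p_{m(k)}$, and call the resulting point $\xi_k\in\Lambda$. The rays from $h_ko$ to $\xi_k$ define a ray $\sigma$ in $Y$. By monotonicity of comparison angles and density,
$$\angle_x(\sigma,\rho^x_p)\ge r\qquad\text{for all }p\in\gamma.$$

By (4.3) there are points $\zeta_k$ with $\angle(q,\zeta_k)\le\pi/2$ and $\angle(\zeta_k,\xi_k)\le r-\pi/2$. The rays from $h_ko$ to $\zeta_k$ define a ray $\tau$ in $Y$ with $\angle_x(\tau,\sigma)\le r-\pi/2$. Hence
$$\angle_x(\tau,\rho^x_p)\ge\pi/2\qquad\text{for all }p\in\gamma. \tag{4.4}$$
On the other hand, all comparison angles at $x$ between $\tau$ and $\rho_q^x$ are at most $\pi/2$. So these two rays span a flat quadrant. Its inner normal $z$ at $y$ is a midpoint of the two directions of $\rho^x_q$ at $y$.

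Let $b$ be the Busemann function of $\tau$ with $b(x)=0$. Then $b(y)=0$, and $b$ has derivative $-1$ in the direction $z$. By (4.4), $b\ge0$ on $\Pi_\gamma$, so its derivative at $y$ is nonnegative in every direction tangent to $\Pi_\gamma$. Since $b$ is Lipschitz, $z$ is not such a direction. $\square$

*Proof of Theorem 4.1.* Choose $\xi_1,\dots,\xi_4\in\Lambda$ at pairwise angle $\pi$, each of which satisfies (3.1) for some sample path. Each ball $B(\xi_i,\pi-r)$ meets $K$. To see this, take $q\in K$, and by Lemma 3.4 take $\eta\in\Lambda$ with $\angle(q,\eta)\ge r$. Then apply Lemmas 3.1(b) and 3.2 to the pair $(\xi_i,\eta)$ and the constant sequence $q$.

By Proposition 3.3, for every $t\in(\pi-r,\pi/2)$ there are $i\ne j$ with
$$K\cap B(\xi_i,t)\cap B(\xi_j,\pi-t)\ne\emptyset .$$
So one pair $(\xi,\eta)=(\xi_i,\xi_j)$ works for all $t$ in a non-null set $I$. For a Tits geodesic $\gamma\colon[0,\pi]\to\partial_TX$ from $\xi$ to $\eta$, put
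$$I_\gamma=\{t\in(0,\pi/2)\mid\gamma(t)\in K\}.$$
These sets cover $I$. Each $\gamma$ is determined by its midpoint. Call $\gamma$ *isolated* if its midpoint is isolated, in the cone topology, among the midpoints of $\xi,\eta$. Only countably many $\gamma$ are isolated.

*Claim 1. If $t<t'$ belong to $I_\gamma$, then $t'-t\in\Theta(X)$.*

Take $\lambda_k=k$. By (3.1), the point $x=\rho_\xi(\ell)$ is represented by a sequence in $Ho$. The ray $\rho_{\gamma(t)}$ from $o$ and the ray $\rho^x_{\gamma(t')}$ from $x$ make angles $t<t'$ with the direction of $\rho_\xi$. So they cross in the interior of $\Pi_\gamma$, at the angle $t'-t$. Both branch there by Lemma 4.4, and Proposition 4.3 applies.

*Claim 2. If $\gamma$ is not isolated, then $I_\gamma\subset\Theta(X)$.*

Let $\zeta=\gamma(\pi/2)$, and let $\zeta_k\ne\zeta$ be midpoints of $\xi,\eta$ converging to $\zeta$. By Lemma 2.2(a), $\angle(\zeta,\zeta_k)=\pi$. So for large $k$ there is $\lambda_k$ with
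$$d(c_\zeta(\lambda_k),c_{\zeta_k}(\lambda_k))=\lambda_k,$$
and $\lambda_k\to\infty$. Use these scales to define $Y$, and let $\rho'$ be the ray defined by the rays $c_{\zeta_k}$.

The parallel set in $Y$ of the line $\rho_\xi\cup\rho_\eta$ has the form $\mathbb R\times T$, with $o\in\{0\}\times T$. Since $Y$ has dimension at most 2, $T$ is an $\mathbb R$-tree. All comparison angles at $o$ of $\rho_\zeta$ or $\rho'$ with $\rho_\xi$ or $\rho_\eta$ are at most $\pi/2$. So both rays lie in $\{0\}\times T$, and $\Pi_\gamma=\mathbb R\times\rho_\zeta$. Since $d(\rho_\zeta(1),\rho'(1))=1$, they separate at time $1/2$. Hence the line $\mathbb R\times\{\rho_\zeta(1/2)\}$ branches at all of its points. For $t\in I_\gamma$, the ray $\rho_{\gamma(t)}$ crosses this line at the angle $t$, and it branches there by Lemma 4.4. Proposition 4.3 proves the claim.

If $\Theta(X)$ were null, then each $I_\gamma$ would be null by Claim 1. By Claim 2, $I$ is covered by $\Theta(X)$ and countably many sets $I_\gamma$. So $I$ would be null, a contradiction. $\square$

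## 5. SINGULAR ANGLES

In this section $X$ is the universal cover of a closed nonpositively curved $C^\infty$ manifold $M$, with curvature tensor $R$.

**Theorem 5.1.** *(a) If $M$ is real analytic and $X$ has no 3-flat, then $\Theta(X)$ is finite.*

*(b) If all 2-flats of $X$ are nondegenerate, then $\Theta(X)$ is a null set.*

The idea is that the angle between two singular directions does not change under translation along the flat, so it can only vary in directions with zero Lyapunov exponents. The use of subanalytic families of flats and the integration of Jacobi fields along them follow [BS91] and [BBE85]. We start with a known fact, and include its proof.

**Lemma 5.2.** *Let $m$ be a probability measure on the unit tangent bundle of $M$ which is invariant under the geodesic flow. Along $m$-almost every geodesic $c$, each Jacobi field $J$ for which $|J|+|J'|$ grows subexponentially in both directions satisfies $R(J,c')c'=0$.*

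*Proof.* Let $n=\dim M$. By Oseledets' theorem, the Jacobi fields along almost every geodesic split as $\mathcal J^-\oplus\mathcal J^0\oplus\mathcal J^+$, according to the sign of the exponent. The Wronskian is an invariant symplectic form, so $\mathcal J^-$ and $\mathcal J^+$ have the same dimension $k$.

The fields which are bounded in backward time form an invariant subbundle $G$ of dimension $n$. They satisfy $J'=UJ$, where $U$ is symmetric, bounded and nonnegative. The bundle $G$ contains $\mathcal J^+$ and meets $\mathcal J^-$ trivially, so $G^0=G\cap\mathcal J^0$ has dimension $n-k$.

The logarithmic derivative of the volume spanned by the values of a basis of $G^0$ is the trace of $U$ on their span. It is nonnegative and has time average zero, so it vanishes almost everywhere. Hence the fields in $G^0$ are parallel. The fields $J_1+tJ_2$ with $J_1,J_2\in G^0$ then form a space of dimension $2(n-k)$, which is all of $\mathcal J^0$. They satisfy $J''=0$. $\square$

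Let $\mathcal O$ be the bundle of orthonormal pairs $e=(e_1,e_2)$ over $M$. For $y\in\mathbb R^2$ put $f_e(y)=\exp(y_1e_1+y_2e_2)$. Let $\phi_y(e)$ be the parallel translate of $e$ along $t\mapsto f_e(ty)$, $0\le t\le1$. Each $\phi_y$ is a diffeomorphism of $\mathcal O$. Let $\mathcal Z\subset\mathcal O$ be the compact set of those $e$ for which a lift of $f_e$ to $X$ is an isometric embedding. On $\mathcal Z$ the maps $\phi_y$ form an action of $\mathbb R^2$, and
$$f_{\phi_ye}(y')=f_e(y+y'). \tag{5.1}$$

We will consider flats with additional data. Let $N\to\mathcal O$ be a smooth bundle to which the family $\phi_y$ lifts smoothly. Let $Z\subset N$ be a compact invariant set over $\mathcal Z$ on which the lifts form an action. Let $\theta$ be a smooth function on $N$, with values in $\mathbb R$ or in a circle, which is constant on the orbits in $Z$.

Define $T_zZ\subset T_zN$ as the common kernel of the differentials of all smooth functions vanishing on $Z$. Where $Z$ is a submanifold, this is its tangent space. Smooth maps which agree on $Z$ have the same differential on $T_zZ$. So the spaces $T_zZ$ form a Borel vector bundle on which $D\phi_y$ is a cocycle, and $d\theta$ is invariant on it.

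For $w\in T_zZ$ let $J_w(y)$ be the derivative of $f_e(y)$ in the direction $w$. By (5.1),
$$J_{D\phi_yw}(y')=J_w(y+y').$$
Thus $J_w$ is a Jacobi field along every line of the flat, and $|J_w(y)|+|\nabla J_w(y)|\le C|D\phi_yw|$ for a constant $C$. Put
$$E_z=\{w\in T_zZ\mid R(J_w,u)u=0\text{ for all vectors }u\text{ tangent to the flat}\}.$$

**Lemma 5.3.** *Let $m$ be an invariant probability measure on $Z$. For $m$-almost every $z$, if $d\theta$ vanishes on $E_z$, then it vanishes on $T_zZ$.*

*Proof.* Apply Oseledets' theorem to $\phi_{(1,0)}$ acting on $TZ$. Since $d\theta$ is bounded and invariant, it vanishes on all subspaces with nonzero exponent. The subbundle with exponent zero is $\mathbb R^2$-invariant, and we apply the same argument to it with $\phi_{(0,1)}$. So it suffices to show that a vector $w$ with exponent zero for both maps lies in $E_z$.

For such $w$, the field $J_w$ grows subexponentially along every line parallel to a coordinate axis. The images of $m$ under $z\mapsto e_1$ and $z\mapsto e_2$ are invariant under the geodesic flow. By Lemma 5.2 and Fubini's theorem, for almost every $z$ we get $R(J_w,e_i)e_i=0$ at almost every point of the flat, hence at every point. The semidefinite form $u\mapsto\langle R(J_w,u)u,J_w\rangle$ on the tangent plane thus has trace zero, and it vanishes. As $R(\cdot,u)u$ is semidefinite, $R(J_w,u)u=0$. $\square$

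Since $\mathbb R^2$ is amenable, each nonempty level set of $\theta$ in $Z$ carries an invariant probability measure.

The next lemma extends the orthogonality of intersecting higher rank submanifolds in dimension 4 [Sch89].

**Lemma 5.4.** *If $M$ is real analytic and $X$ has no 3-flat, then a 2-flat $F$ has only finitely many singular directions.*

*Proof.* By (5) of Section 2, no other flat is parallel to $F$. Write $P(u)$ for the parallel set of a line of $F$ with direction $u$. By (2) and (5), $u$ is singular exactly when $P(u)\ne F$.

Fix $x\in F$. Let $u'\ne\pm u$, let $v\in T_xP(u')$ be normal to $F$, and put $p=\exp v$. The line through $p$ parallel to $u'$ has bounded, hence constant, distance from $P(u)$. So its projection to $P(u)$ is a parallel line. Together with the $\mathbb R$-factor of $P(u)$, this line spans a flat parallel to $F$, which must be $F$. Thus the projection of $p$ to $P(u)$ lies in $F$, and so it is $x$. This means that $v\perp T_xP(u)$.

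So the normal spaces of $F$ in the various $P(u)$ are mutually orthogonal at $x$, and only finitely many are nonzero. $\square$

*Proof of Theorem 5.1(a).* Take $N=\mathcal O\times\mathbb R$, with $\theta$ the second coordinate. Let $Z_0$ be the set of $(e,\theta)\in\mathcal Z\times[0,\pi]$ such that $e_1$ and $\cos\theta\,e_1+\sin\theta\,e_2$ are singular directions of the flat of $e$. This set is invariant, and $\Theta(X)\subset\theta(Z_0)$.

The set $\mathcal Z$ is analytic, being defined by the equations $d(f_e(y),f_e(y'))^2=|y-y'|^2$ in $X$. A direction $u$ of a flat is singular exactly when $(u,v)\in\mathcal Z$ for some unit normal vector $v$. So $Z_0$ is the projection of a compact semianalytic set, and hence is compact and subanalytic. We refer to [BM88] for such sets.

Suppose that $\theta(Z_0)$ is infinite. Among the compact invariant subanalytic subsets of $Z_0$ with infinite image under $\theta$, choose $Z$ of least dimension $d$. Then $\theta(Z)$ contains an interval. The points near which $Z$ is not an analytic submanifold of dimension $d$ form a compact subanalytic set of smaller dimension [BM88, Section 7]. This set is invariant, so its image is finite. Hence there is an open interval $I\subset\theta(Z)$ such that $Z_I=Z\cap\theta^{-1}(I)$ is an analytic manifold of dimension $d$.

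On $Z_I$, the space $E_z$ is the common kernel of a family of analytic 1-forms. Let $B\subset Z_I$ be the set of points where $\dim E_z$ exceeds its minimum on the connected component. It is an invariant analytic subset of dimension less than $d$, and $E$ is an analytic subbundle outside $B$. By the minimality of $d$, each compact subinterval of $I$ contains only finitely many points of $\theta(B)$.

By Sard's theorem, $\theta|_{Z_I}$ therefore has a regular value in $I\setminus\theta(B)$. Apply Lemma 5.3 to an invariant measure on that level. It gives a point $z\notin B$ at which $d\theta$ does not vanish on $E_z$. Integrating a local section of $E$, we get a curve $(e(s),\theta(s))$ in $Z$ which is tangent to $E$ and has $\theta'(0)\ne0$.

Lift this curve to $X$, and let $F_s$ be the flat of $e(s)$. The variation fields satisfy $J''=0$ along lines, so
$$|\partial_sf_{e(s)}(y)|\le C(1+|y|)$$
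for small $s$. Hence the end point of each ray $t\mapsto f_{e(s)}(ty)$ is a Lipschitz function of $s$ for the *Tits* metric, uniformly in $y\neq0$. Small balls of $\partial_TX$ are $\mathbb R$-trees, and two segments in a tree with nearby end points coincide away from their ends. So $\partial_TF_s=\partial_TF_0$ for small $s$.

The two marked singular points now move continuously in the set of singular points of this circle, which is finite by Lemma 5.4. So they are constant, and so is their distance $\theta(s)$. This is a contradiction. $\square$

*Proof of Theorem 5.1(b).* For $e\in\mathcal O$ put $B=R(\cdot,e_1)e_1+R(\cdot,e_2)e_2$.

Let $u$ be a singular direction of a flat $F$, and let $n$ be the unit direction of $F$ orthogonal to $u$. We claim that $F$ carries a parallel unit normal field $v$ such that
$$R(v,a)a=\langle a,n\rangle^2Bv\qquad\text{for all }a\text{ tangent to }F. \tag{5.2}$$
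Indeed, $P(u)=\mathbb R\times Q$ is a closed convex set which properly contains $F=\mathbb R\times c$. By [CG72, Section 1], it is the closure of a convex totally geodesic submanifold $\mathbb R\times Q^\circ$, of dimension at least 3. Approximate $c|_{[-k,k]}$ by segments $c_k\subset Q^\circ$. The strip $\mathbb R\times c_k$ has a parallel unit normal field tangent to $\mathbb R\times Q^\circ$. This field satisfies (5.2), because $\mathbb R\times Q^\circ$ is a totally geodesic product. A limit of these fields proves the claim.

Let $N$ be the manifold of tuples $(e,v_1,v_2,\theta_1,\theta_2)$, where the $v_i$ are unit vectors normal to $e$ and $\theta_i\in\mathbb R/2\pi\mathbb Z$. The maps $\phi_y$ lift by parallel translation. Put $n_i=-\sin\theta_i\,e_1+\cos\theta_i\,e_2$ and $\theta=\theta_1-\theta_2$. Let $Z$ be the set of tuples such that $e\in\mathcal Z$ and each $v_i$ extends to a parallel field along the flat which satisfies (5.2) with $n=n_i$. Then $Z$ is compact, $\mathbb R^2$ acts on it, and $\Theta(X)\subset\theta(Z)$.

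Let $V\subset Z$ be the open set where $B$ is negative definite on the normal space of $e$. By nondegeneracy, $V$ meets every orbit. So it has positive measure for every invariant probability measure.

We show that $d\theta$ vanishes on $E_z$ for $z\in V$. If $w\in E_z$, then $BJ_w=0$, so $J_w$ is tangent to the flat near $y=0$. The $\mathcal O$-component of $w$ is therefore the velocity of a rigid motion of $e$ inside the flat. This motion lifts to a curve in $Z$ with constant $\theta$: translations act by $\phi_y$, and a rotation of $e$ is compensated by shifting $\theta_1$ and $\theta_2$ equally. Subtracting its velocity, we are left with a vector $w\in T_zZ$ whose $\mathcal O$-component is zero.

Differentiate (5.2) at the foot point in this direction, with $a$ a fixed combination of $e_1$ and $e_2$. Denoting derivatives by a dot, we get
$$\big(R(\cdot,a)a-\langle a,n_i\rangle^2B\big)\dot v_i=2\langle a,n_i\rangle\langle a,\dot n_i\rangle\,Bv_i .$$
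The operator on the left is symmetric and annihilates $v_i$, while $\langle Bv_i,v_i\rangle\ne0$. Taking the inner product with $v_i$ gives $\langle a,n_i\rangle\langle a,\dot n_i\rangle=0$ for all $a$. Hence $\dot\theta_i=0$ and $d\theta(w)=0$.

By Lemma 5.3, every nonempty level set of $\theta$ in $Z$ now contains a point $z$ with $d\theta=0$ on $T_zZ$.

Each $z\in Z$ has a neighborhood in $Z$ which lies in a smooth submanifold $S\subset N$ with $T_zS=T_zZ$. This equality also holds at those points $z'$ of the neighborhood where $\dim T_{z'}Z=\dim T_zZ$. So there are countably many submanifolds $S$ such that each $z\in Z$ lies in one of them with $T_zS=T_zZ$. Every element of $\theta(Z)$ is thus a critical value of $\theta$ on one of these submanifolds. By Sard's theorem, $\theta(Z)$ is null. $\square$

## 6. PROOF OF THE MAIN THEOREMS

Amenable subgroups of $\Gamma$ are virtually abelian, and every nonamenable group has a finitely generated nonamenable subgroup. So in each proof it suffices to find $F_2$ in a finitely generated nonamenable subgroup $H$.

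*Proof of Theorem 1.3.* By Theorem 4.1 we may assume that $H$ fixes a point $q\in\partial_\infty X$. Let $S$ be a finite generating set of $H$, and put
$$D=\{x\in X\mid d(x,sx)\le d(o,so)\text{ for all }s\in S\}.$$
This set is closed and convex, and it contains the ray from $o$ to $q$.

The centralizer of $H$ in $\Gamma$ acts cocompactly on $D$. Indeed, if $\gamma\in\Gamma$ moves a point of $D$ into a fixed compact set, there are only finitely many possibilities for the tuple $(\gamma s\gamma^{-1})_{s\in S}$, so these $\gamma$ lie in finitely many cosets of the centralizer. The centralizer is therefore an infinite group acting geometrically on a Hadamard space. By [Swe99] it contains an element $g$ of infinite order.

The centralizer $\Gamma_g$ of $g$ contains $H$ and acts geometrically on $\mathrm{Min}(g)=\mathbb R\times Q$ [Rua01]. Hence $\Gamma_g/\langle g\rangle$ acts geometrically on $Q$. Since $X$ has no 3-flat, $Q$ has no 2-flat, and $\Gamma_g/\langle g\rangle$ is a hyperbolic group by the flat plane theorem [BH99]. The image of $H$ in it is nonamenable, so it contains $F_2$. Then so does $H$. $\square$

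*Proof of Theorem 1.2.* A 2-flat inside a 3-flat is degenerate, so the universal cover has no 3-flat. Apply Theorems 5.1(b) and 1.3.

For the last statement, suppose that a nonzero normal vector $v$ of a flat $F$ at $x$ spans only planes of curvature zero with vectors of $T_xF$. Then the sectional curvature has mean zero on the 3-dimensional space $T_xF\oplus\mathbb Rv$, so it vanishes there. $\square$

*Proof of Theorem 1.1.* Let $X$ be the universal cover of $M$. If $\pi_1(M)$ does not contain $\mathbb Z^3$, then $X$ has no 3-flat by [BS91]. Whenever $X$ has no 3-flat, Theorems 5.1(a) and 1.3 give the result. A 3-manifold with a 3-flat is flat. It remains to treat the case that $\dim M=4$ and $X$ contains a 3-flat.

*Case 1: $X$ has a Euclidean de Rham factor.* By [Ebe83], a finite index subgroup of $\pi_1(M)$ is isomorphic to $\mathbb Z^k\times\pi_1(M')$, where $M'$ is a closed nonpositively curved manifold of dimension at most 3. The group $\pi_1(M')$ satisfies the Tits alternative [Xie04], and hence so does $\pi_1(M)$.

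*Case 2: $X$ has no Euclidean de Rham factor.* A product of two nonflat surfaces has no 3-flat, so $X$ is irreducible. We use the following results of [Sch89] and [HS98], which are also recalled in [Xie04, Section 2].

- There are countably many maximal higher rank submanifolds, and each has a cocompact stabilizer. Each is a 2-flat, a 3-flat, or a product $Q\times\mathbb R$ with $Q$ a visibility surface. Let $\mathcal W$ be the set of those of the last kind.
- Two distinct members of $\mathcal W$ are disjoint or meet in a 2-flat.
- A component of $\partial_TX$ is a point, an interval of length less than $\pi$, the boundary of a flat, or a union of sets $\partial_TW$ with $W\in\mathcal W$.

Suppose that $H$ does not contain $F_2$. By Proposition 3.5, $\Lambda$ lies in one component of $\partial_TX$. This component is not Tits compact, by Lemma 3.1(a). Hence $\nu(\partial_\infty W)>0$ for some $W\in\mathcal W$.

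We claim that $\nu(\partial_\infty W_1\cap\partial_\infty W_2)=0$ for distinct $W_1,W_2\in\mathcal W$. Let $A$ be the union of the boundaries of all maximal higher rank submanifolds which are flats, the boundaries of the 2-flats in which two members of $\mathcal W$ meet, and the end points of the $\mathbb R$-factors of the members of $\mathcal W$. By Lemma 3.1(a), $\nu(A)=0$.

If the claim fails, the intersection contains points $\xi,\eta\notin A$ with $\angle(\xi,\eta)=\pi$. For $i=1,2$ they are joined by a line in a 2-flat $F_i\subset W_i$. The parallel set $P$ of these lines contains $F_1$ and $F_2$, and it lies in a maximal higher rank submanifold. As $\xi\notin A$, that submanifold belongs to $\mathcal W$, and the lines are not parallel to its $\mathbb R$-factor. So $P$ is a 2-flat. Then $F_1=F_2=W_1\cap W_2$, which contradicts $\xi\notin A$. This proves the claim.

The function $W\mapsto\nu(\partial_\infty W)$ on $\mathcal W$ is therefore nonzero and summable, so it attains its maximum on a finite set. Since $\nu$ is stationary, this set is $H$-invariant. Thus a finite index subgroup of $H$ lies in the stabilizer of some $W\in\mathcal W$. That stabilizer is the fundamental group of a closed nonpositively curved real analytic manifold whose universal cover $W$ has no 3-flat. By the first part of the proof, $H$ contains $F_2$, a contradiction. $\square$

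## REFERENCES

[AB98] S. Adams and W. Ballmann, *Amenable isometry groups of Hadamard spaces*, Math. Ann. 312 (1998).

[BBE85] W. Ballmann, M. Brin and P. Eberlein, *Structure of manifolds of nonpositive curvature. I*, Ann. of Math. 122 (1985).

[BGS85] W. Ballmann, M. Gromov and V. Schroeder, *Manifolds of nonpositive curvature*, Birkhäuser, 1985.

[BH99] M. Bridson and A. Haefliger, *Metric spaces of non-positive curvature*, Springer, 1999.

[BM88] E. Bierstone and P. Milman, *Semianalytic and subanalytic sets*, Publ. Math. IHÉS 67 (1988).

[BS91] V. Bangert and V. Schroeder, *Existence of flat tori in analytic manifolds of nonpositive curvature*, Ann. Sci. École Norm. Sup. 24 (1991).

[CG72] J. Cheeger and D. Gromoll, *On the structure of complete manifolds of nonnegative curvature*, Ann. of Math. 96 (1972).

[Ebe83] P. Eberlein, *Euclidean de Rham factor of a lattice of nonpositive curvature*, J. Differential Geom. 18 (1983).

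[HIJKW26] J. Hou, H. Izeki, R. Ji, A. Karlsson and Y. Wu, *Torsion subgroups and fixed-point rigidity in CAT(0) geometry*, arXiv:2603.26158.

[Hin04] M. A. Hindawi, *Large scale geometry of 4-dimensional closed nonpositively curved real analytic manifolds*, arXiv:math/0412258.

[HK05] G. C. Hruska and B. Kleiner, *Hadamard spaces with isolated flats*, Geom. Topol. 9 (2005).

[HS98] C. Hummel and V. Schroeder, *Tits geometry associated with 4-dimensional closed real-analytic manifolds of nonpositive curvature*, J. Differential Geom. 48 (1998).

[Kle99] B. Kleiner, *The local structure of length spaces with curvature bounded above*, Math. Z. 231 (1999).

[KM99] A. Karlsson and G. Margulis, *A multiplicative ergodic theorem and nonpositively curved spaces*, Comm. Math. Phys. 208 (1999).

[Lee00] B. Leeb, *A characterization of irreducible symmetric spaces and Euclidean buildings of higher rank by their asymptotic geometry*, Bonner Math. Schriften 326 (2000).

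[OP22] D. Osajda and P. Przytycki, *Tits alternative for 2-dimensional CAT(0) complexes*, Forum Math. Pi 10 (2022).

[PS09] P. Papasoglu and E. Swenson, *Boundaries and JSJ decompositions of CAT(0)-groups*, Geom. Funct. Anal. 19 (2009).

[Ric19] R. Ricks, *A rank rigidity result for CAT(0) spaces with one-dimensional Tits boundaries*, Forum Math. 31 (2019).

[Rua01] K. Ruane, *Dynamics of the action of a CAT(0) group on the boundary*, Geom. Dedicata 84 (2001).

[Sch89] V. Schroeder, *Structure of flat subspaces in low-dimensional manifolds of nonpositive curvature*, Manuscripta Math. 64 (1989).

[Sta22] S. Stadler, *Rank rigidity for CAT(0) spaces without 3-flats*, arXiv:2212.07100.

[SW05] M. Sageev and D. Wise, *The Tits alternative for CAT(0) cubical complexes*, Bull. London Math. Soc. 37 (2005).

[Swe99] E. Swenson, *A cut point theorem for CAT(0) groups*, J. Differential Geom. 53 (1999).

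[Tit72] J. Tits, *Free subgroups in linear groups*, J. Algebra 20 (1972).

[Xie04] X. Xie, *Tits alternative for closed real analytic 4-manifolds of nonpositive curvature*, Topology Appl. 136 (2004).
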